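\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheoremstyle{num}{8pt}{8pt}{\itshape}{}{\bfseries}{.}{ }{(\thmnumber{#2}) \thmname{#1}}
\theoremstyle{num}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\cx}{\C^\times}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Dol}{{\rm Dol}}
\newcommand{\DR}{{\rm DR}}
\newcommand{\Hod}{{\rm Hod}}
\newcommand{\tp}{{\rm temp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
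\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Mirror symmetry and the Hodge numbers\smallskip\\ of Hitchin's metric}

\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
The moduli spaces of flat $\SL_r$- and $\PGL_r$-connections on a curve are Strominger-Yau-Zaslow mirror partners, yet their mixed Hodge numbers violate the mirror identity $h^{p,q}(\hat M)=h^{n-p,q}(M)$. Hausel and Thaddeus suggested looking for Hodge numbers defined by the metric instead. We show that Dolbeault cohomology with polynomial growth provides them. For Hitchin's metric it is finite-dimensional, with coefficients in any tensor bundle, and it agrees with algebraic coherent cohomology. The resulting Hodge numbers add up to the Betti numbers, and they satisfy the mirror identity in every rank and all coprime degrees. The proof rests on an estimate for the metric which is uniform over the whole moduli space, singular Hitchin fibers included.
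\end{quote}}

A compact Calabi-Yau manifold has finite-dimensional Dolbeault cohomology, and mirror symmetry reflects its Hodge diamond. For a noncompact one it is not clear what the diamond should be. Ordinary Dolbeault cohomology is usually infinite-dimensional, $L^2$ cohomology does not even contain the constants, and mixed Hodge theory needs an algebraic structure, which a sigma model does not supply.

Hausel and Thaddeus \cite{ht} met this difficulty for the spaces $M$ and $\hat M$ of flat $\SL_r$- and $\PGL_r$-connections on a curve. They proved that these spaces, with suitable $B$-fields, are fibered by dual special Lagrangian tori. They also conjectured that the two have equal stringy mixed Hodge numbers. That conjecture is now a theorem of Groechenig-Wyss-Ziegler \cite{gwz}, refined by Loeser-Wyss \cite{lw} and Maulik-Shen \cite{ms}. But the introduction to \cite{ht} records two defects of the statement. The usual mirror identity is false for these numbers. Moreover, the numbers change when the same complex manifold is given its other natural algebraic structure, that of a character variety. The authors propose that a definition in terms of the metric might be better.

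This paper supplies such a definition and proves the mirror identity for it. We take the $\dbar$-cohomology of forms that grow at most polynomially with distance, and call it {\em tempered cohomology}. Measured in this way $M$ behaves like a compact manifold, although it is Stein. Every tensor bundle has finite-dimensional cohomology, the Hodge numbers with $p+q=k$ add up to $b_k(M)$, and
$$h^{p,q}_\tp(\hat M)=h^{n-p,q}_\tp(M),\qquad n=\dim_\C M.$$
Furthermore, $h^{p,q}_\tp$ is the dimension of the cohomology having degree $p$ along the special Lagrangian fibers and degree $q$ along the base, the singular fibers being accounted for by the perverse filtration.

The main obstacle is that Hitchin's metric is not explicit. Its asymptotics are well understood along rays of smooth Hitchin fibers, through the work of Mazzeo-Swoboda-Weiss-Witt \cite{msww}, Fredrickson \cite{fred}, Mochizuki \cite{moch} and others. Cohomology, however, requires control in every direction, and in the complex structure of flat connections. We obtain it from a maximum principle, which bounds the Hessian of the energy by the rank $r$.

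The algebraic half of the argument has several precursors. The cohomology of the structure sheaf on spaces of connections was studied by Laumon \cite{lau} and Rothstein \cite{roth} in rank one, by Arinkin \cite{ari} for Painlev\'e VI, and by Frenkel-Teleman \cite{ft} on the moduli stack. Shen-Yin \cite{sy} showed that perverse numbers equal Hodge numbers for {\em compact\/} hyperk\"ahler manifolds. Our noncompact version is deduced from Schnell's symplectic hard Lefschetz theorem \cite{sch}. The very last step uses the theorem of Maulik-Shen \cite{ms}, so we do not obtain a new proof of the original conjecture. We also leave open the cases of other structure groups and of non-coprime degree.

The paper is arranged as follows. Tempered Hodge numbers are defined in \S\ref{s:def}, the moduli spaces are reviewed in \S\ref{s:rev}, and the main result is stated in \S\ref{s:main}. The metric is estimated in \S\ref{s:hess}, and in \S\ref{s:gaga} the estimate is used to identify tempered with algebraic cohomology. After some preparation in \S\ref{s:wt}, we prove finiteness in \S\ref{s:fin}, calculate the Hodge numbers in \S\ref{s:forms}, and compare the two sides in \S\ref{s:mirror}.

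A word on conventions. Coherent cohomology without a subscript is algebraic unless the sheaf is only analytic. The letters $c$ and $N$ denote positive constants that may change from line to line.

\section{Tempered Hodge numbers}\label{s:def}

\noindent{\bf Manifolds.}
Let $Y$ be a connected complete K\"ahler manifold, and let $R$ be one plus the distance from a basepoint. Let $W$ be a holomorphic Hermitian vector bundle. A measurable $W$-valued $(0,q)$-form $\alpha$ is {\em tempered\/} if $R^{-N}\alpha$ and $R^{-N}\dbar\alpha$ are square-integrable for some $N$, the derivative being taken in the sense of distributions. Tempered forms make up a complex under $\dbar$. We write $H^q_\tp(Y,W)$ for its cohomology, and put
$$h^{p,q}_\tp(Y)=\dim H^q_\tp(Y,\Om^p).$$
These numbers depend only on the K\"ahler manifold, and for compact $Y$ they are the usual Hodge numbers.

By a {\em tensor bundle\/} we mean a bundle associated to the holomorphic tangent bundle by an algebraic representation of the general linear group. It carries the induced metric.

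If $Y$ is hyperk\"ahler of complex dimension $n$, then powers of the holomorphic symplectic form give parallel isomorphisms $\Om^p\cong\Om^{n-p}$. Hence
\begin{equation}\label{e:sym}
h^{p,q}_\tp(Y)=h^{n-p,q}_\tp(Y).
\end{equation}
This is the symmetry that mixed Hodge numbers lack.

\medskip\noindent{\bf Orbifolds and \boldmath$B$-fields.}
Let a finite abelian group $\Ga$ act on a hyperk\"ahler manifold $Y$, preserving all the structure, with connected fixed loci $Y^\ga$. An equivariant flat unitary gerbe $B$ induces an equivariant flat unitary line bundle $L_{B,\ga}$ on each $Y^\ga$ \cite[\S4]{ht}. The fermionic shift $F(\ga)$ is half the complex codimension of $Y^\ga$. Following the stringy recipe of \cite{ht}, we set
\begin{equation}\label{e:st}
h^{p,q}_\tp(Y/\Ga;B)=\sum_{\ga\in\Ga}\dim H_\tp^{q-F(\ga)}\bigl(Y^\ga,\Om^{p-F(\ga)}\otimes L_{B,\ga}\bigr)^\Ga .
\end{equation}
When $\Ga$ is trivial the gerbe has no effect.

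\section{Higgs bundles and the twistor family}\label{s:rev}

Let $C$ be a smooth projective curve of genus $g\ge2$ with a conformal metric. Fix $r\ge2$ and $d$ coprime to $r$. Let $M=M^d$ be the moduli space of solutions $(\dbar_E,\phi)$ of Hitchin's equations on a Hermitian bundle of rank $r$ and degree $d$, with fixed determinant and $\tr\phi=0$. Its complex dimension is $n=2m$, where $m=(r^2-1)(g-1)$.

\medskip\noindent{\bf Standard facts.}
We use the following; see \cite{hit,duke,simp} and \cite[\S\S2, 6]{ht}.

\begin{itemize}
\item The $L^2$ metric on $M$ is complete and hyperk\"ahler, with complex structures $I,J,K$. The complex manifold $(M,I)$ is the moduli space $M_\Dol$ of stable Higgs bundles.

\item The circle action $\phi\mapsto e^{i\vartheta}\phi$ is generated by a Killing field $X$. The {\em energy\/} $f=\frac12\|\phi\|^2$ is proper, and its gradient is $-IX$.

\item There is a smooth quasi-projective family $\la:M_\Hod\to\C$ whose fiber over $0$ is $M_\Dol$ and whose fiber over $1$ is the space $M_\DR$ of flat connections. The group $\cx$ acts on it, with $\la$ of weight $1$. Every point has a limit as $t\to0$, and the fixed locus is projective.

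\item As a complex manifold, $M_\Hod$ is the twistor family $M\times\C$, with complex structure $I_\la\oplus i$. Here $I_\la$ is a combination of $I,J,K$ in which $I$ has coefficient $(1-|\la|^2)/(1+|\la|^2)$. The unit circle in $\cx$ acts diagonally.

\item The Hitchin map $\mu:M_\Dol\to V\cong\C^m$ is flat and projective. It is Lagrangian for the algebraic symplectic form $\sigma$, which has weight $1$. The linear coordinates $x_1,\dots,x_m$ on $V$ have weights $d_j\ge2$.

\item The second Betti number of $M$ is $1$. Indeed, this holds for the moduli space of stable bundles \cite{ab}, whose cotangent bundle is open in $M_\Dol$ with complement of codimension at least $2$.
\end{itemize}

\noindent{\bf Fixed loci.}
The group $\Ga={\rm Pic}^0C[r]$ acts on all of the above by tensor product. The $\PGL_r$ space is $\hat M^d=M^d/\Ga$, and it carries the gerbe $\hat B$ of \cite[\S3]{ht}.

Throughout, $Z$ denotes a fixed locus $M^\ga$, the case $Z=M$ being included, and $2l$ is its complex dimension. It is a hyperk\"ahler submanifold preserved by the circle, with its own spaces $Z_\Dol$, $Z_\DR$ and $Z_\Hod$. By \cite[\S7]{ht} and \cite[\S1.2]{ms}, $Z_\Dol$ is isomorphic to one component of a moduli space of Higgs bundles on the cyclic cover defined by $\ga$. It therefore has a $\Ga$-equivariant projective Lagrangian fibration $\mu_Z$ over an affine space $V_Z$, and $\mu|_Z$ is the composite of $\mu_Z$ with a finite map.

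The decomposition theorem gives $R\mu_{Z*}\C\cong\bigoplus_{i=0}^{2l}\mathcal P_i[-i-l]$ with each $\mathcal P_i$ perverse. The perverse filtration $P$ is indexed so that
$$\gr^P_iH^{i+j}(Z,\C)=H^{j-l}(V_Z,\mathcal P_i).$$
Thus $i$ is the degree along the fibers and $j$ the degree along the base.

\section{The main theorem}\label{s:main}

\begin{thm}\label{t:main}
Let $d$ and $e$ be coprime to $r$, and give the de Rham spaces Hitchin's metric.
\begin{itemize}
\item[\rm(i)] For every tensor bundle $W$, the space $H^q_\tp(M^d_\DR,W)$ is finite-dimensional and isomorphic to the algebraic cohomology $H^q(M^d_\DR,W)$.
\item[\rm(ii)] We have $h^{p,q}_\tp(M^d_\DR)=\dim\gr^P_pH^{p+q}(M^d,\C)$. In particular,
$$\sum_{p+q=k}h^{p,q}_\tp(M^d_\DR)=b_k(M^d).$$
\item[\rm(iii)] For all $p$ and $q$,
$$h^{p,q}_\tp(\hat M^e_\DR;\hat B^d)=h^{n-p,q}_\tp(M^d_\DR).$$
\end{itemize}
\end{thm}

The choice of complex structure matters. On $M_\Dol$ every polynomial in the $x_j$ is tempered, so finiteness fails. The de Rham structure is the one in which the Hitchin fibers are special Lagrangian.

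\section{The Hessian of the energy}\label{s:hess}

The metric on $M$ is the quotient by unitary gauge transformations of the metric on the space of solutions, which is induced from a flat affine space. An infinitesimal gauge transformation $\psi$ gives the vector $\psi^\#=(-\dbar_E\psi,[\psi,\phi])$. The horizontal lift of $X$ is therefore $(0,i\phi)+(is)^\#$, where $s$ is the traceless Hermitian endomorphism minimizing
\begin{equation}\label{e:min}
\|\dbar_Es\|^2+\|\phi+[s,\phi]\|^2 .
\end{equation}
The minimum value is $|X|^2$.

Up to a constant, $s$ is the logarithmic derivative of the harmonic metric along the $\cx$-flow. Dai and Li \cite{dl} studied this flow by a maximum principle for cyclic Higgs bundles. The following bound holds for every stable Higgs bundle.

\begin{lem}\label{l:s}
At each point of $C$, the eigenvalues of $s$ lie between $-\frac{r-1}2$ and $\frac{r-1}2$.
\end{lem}

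\begin{proof}
Add $\ep\|s\|^2$ to \eqref{e:min}, with $\ep>0$. The quadratic part of \eqref{e:min} defines an elliptic operator, which is invertible because stable Higgs bundles are simple. So the new minimizer converges smoothly to the old one as $\ep\to0$, and it is enough to bound the new one, which we again call $s$. Let $D$ be the unitary connection. The Euler-Lagrange equation says that, at each point and for each Hermitian $\Pi$,
\begin{equation}\label{e:el}
\tfrac12\langle D^*Ds,\Pi\rangle+\ep\langle s,\Pi\rangle+{\rm Re}\,\langle\phi+[s,\phi],[\Pi,\phi]\rangle=0 .
\end{equation}

Let $s_1\ge\dots\ge s_r$ be the eigenvalues of $s$, and put
$$v_k=s_1+\dots+s_k-\tfrac12k(r-k).$$
These are continuous functions on $C$, and $v_0=v_r=0$. Suppose that the maximum of $v_k(y)$ over all $k$ and $y$ is positive. Fix $k$ and $y$ attaining it, so that $0<k<r$. At $y$,
$$s_k-s_{k+1}-1=2v_k-v_{k-1}-v_{k+1}\ge0.$$
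Let $\Pi$ be the orthogonal projection on the first $k$ eigenvectors at $y$, extended by parallel transport along geodesics from $y$. Then $\tr\Pi s\le s_1+\dots+s_k$ near $y$, with equality at $y$. So $\tr\Pi s$ has a local maximum at $y$, and the first term of \eqref{e:el} is nonnegative there. The second term is positive. In an orthonormal eigenbasis the third is
$$\sum_{i\le k<j}(s_i-s_j+1)|\phi_{ij}|^2+(s_i-s_j-1)|\phi_{ji}|^2\ \ge\ 0 .$$
This contradicts \eqref{e:el}. Hence $v_k\le0$ for all $k$, and the cases $k=1$ and $k=r-1$ give the lemma.
\end{proof}

\begin{prop}\label{p:hess}
For every tangent vector $v$ of $M$, $|\nabla_vX|\le r|v|$. Equivalently, the Hessian of $f$ has operator norm at most $r$.
\end{prop}

\begin{proof}
Represent $v$ by a horizontal vector $(a,b)$. By the formulas of Gauss and O'Neill, $\nabla_vX$ is the horizontal part of the derivative of $(0,i\phi)+(is)^\#$ in the flat ambient space. That derivative is
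$$(0,ib)+([is,a],[is,b])+(i\dot s)^\#,$$
where $\dot s$ is the derivative of $s$ along $v$. The last term is vertical. The first has norm at most $|v|$, and by Lemma \eqref{l:s} the second has norm at most $(r-1)|v|$.
\end{proof}

We also need to know that $X$ is large at infinity.

\begin{lem}\label{l:grad}
We have $|X|^2\le2f$. There are $\ep,f_0>0$ such that $|X|^2\ge\ep f$ wherever $f\ge f_0$. On $Z$, the ratio of $R$ to $\sqrt{1+f}$ is bounded above and below.
\end{lem}

\begin{proof}
The first inequality follows by substituting $s=0$ in \eqref{e:min}.

For the second, put $\nu=\max_{2\le k\le r}\|\tr\phi^k\|^{1/k}$. We first recall Simpson's estimate $\sup|\phi|\le c(1+\nu)$ (cf.\ \cite[Lemma 2.7]{hbls}). At a maximum of $|\phi|$, the Bochner formula and Hitchin's equations give $|[\phi,\phi^*]|^2\le c|\phi|^2$. A normal nilpotent matrix is zero, so by homogeneity
$$|\phi|^4\le c\Bigl(|[\phi,\phi^*]|^2+\sum_k|\tr\phi^k|^{4/k}\Bigr).$$
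All norms on $H^0(C,K_C^k)$ are equivalent, and the estimate follows.

Thus $f\le c(1+\nu)^2$, and $\nu\ge1$ once $f$ is large. Choose $k$ attaining the maximum in the definition of $\nu$. Since $\tr\phi^k=\tr\phi^{k-1}(\phi+[s,\phi])$,
$$\nu^k\le c\,\nu^{k-1}\|\phi+[s,\phi]\|\le c\,\nu^{k-1}|X|.$$
Hence $f\le c|X|^2$.

Finally, the first inequality shows that $\sqrt{1+f}$ is Lipschitz. The second shows that the downward gradient line from any point reaches the compact set $\{f\le f_0\}$ within length $c\sqrt f$. The gradient flow preserves $Z$, so the last assertion follows.
\end{proof}

\section{Equality of tempered and algebraic cohomology}\label{s:gaga}

Choose a smooth $\Ga$-equivariant projective compactification $\overline Z$ of $Z_\DR$ whose boundary is a divisor $\Delta$. Let $h$ be a Fubini-Study metric on $\overline Z$. Let $\rho\ge1$ be the reciprocal of the norm of the canonical section of $\cO(\Delta)$, for some smooth semialgebraic metric on that bundle.

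\begin{thm}\label{t:metric}
There are $c$ and $N$ such that, on all of $Z_\DR$,
$$\rho\le cR^N,\qquad R\le c\rho^N,\qquad c^{-1}R^{-N}|v|_h\le|v|\le cR^N|v|_h ,$$
where $|v|$ is the length of a tangent vector in Hitchin's metric.
\end{thm}

\begin{proof}
The idea is to move a given point into a fixed compact subset of $Z_\Hod$ by the $\cx$-action, and to estimate the distortion of each metric along the way.

For $0<t\le1$ write $t\cdot(x,1)=(\Phi_t(x),t)$ in $Z_\Hod=Z\times\C$. The action is holomorphic and the circle acts diagonally, so
$$t\,\frac{d\Phi_t}{dt}=-I_tX .$$
Since $I_t$ is parallel, Proposition \eqref{p:hess} and Gronwall's inequality give
\begin{equation}\label{e:dist}
t^r|v|\le|d\Phi_t(v)|\le t^{-r}|v| .
\end{equation}
The vectors $IX$, $JX$ and $KX$ are orthogonal, so
$$t\,\frac{d}{dt}f(\Phi_t(x))=\frac{1-t^2}{1+t^2}\,|X|^2 .$$
By Lemma \eqref{l:grad} it follows that
\begin{equation}\label{e:en}
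f(\Phi_t(x))\ge t^2f(x),\qquad\text{and}\qquad f(\Phi_t(x))\le\max\bigl(f_0,(2t)^{3\ep/5}f(x)\bigr)\ \text{ for }t\le\tfrac12 .
\end{equation}

Let $\cK\subset Z_\Hod$ be a compact semialgebraic set containing $\{f\le f_0\}\times[0,1]$. For $x\in Z_\DR$, let $\tau(x)$ be the largest $t\in(0,1]$ with $t\cdot x\in\cK$. Since $f$ is bounded on $\cK$, \eqref{e:en} and Lemma \eqref{l:grad} show that $\tau(x)$ exists and that
\begin{equation}\label{e:tau}
c^{-1}R\le\tau^{-1}\le cR^N .
\end{equation}

We now use, three times, the fact that a semialgebraic function of one real variable grows at most polynomially \cite[2.6.1]{bcr}. First, $\tau^{-1}$ is semialgebraic, and by \eqref{e:tau} it is bounded on each compact set $\{\rho\le a\}$. Its supremum there is semialgebraic in $a$, so $\tau^{-1}\le c\rho^N$. Hence $R\le c\rho^N$.

Next, the set of pairs $(x,t)$ with $a^{-1}\le t\le1$ and $t\cdot x\in\cK$ is compact and depends semialgebraically on $a$. So any continuous semialgebraic function of $(x,t)$ is at most $ct^{-N}$ whenever $t\cdot x\in\cK$. Applied to $\rho(x)$, this gives $\rho\le c\tau^{-N}\le cR^N$.

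Finally, let $h'$ be a Fubini-Study metric on $Z_\Hod$. Apply the same remark to the norms of $d\Phi_t$ and its inverse, measured by $h$ on the source and by $h'$ on the target. At $t=\tau(x)$ both are at most $c\tau^{-N}$. On the compact set $\cK$, the metric $h'$ along the fibers of $\la$ is uniformly equivalent to Hitchin's metric. Together with \eqref{e:dist} and \eqref{e:tau}, this proves the remaining inequalities.
\end{proof}

The passage from such estimates to a comparison of cohomology is classical, in the spirit of Cornalba-Griffiths \cite{cg}.

\begin{thm}\label{t:gaga}
For every tensor bundle $W$ on $Z_\DR$, there is a $\Ga$-equivariant isomorphism $H^q_\tp(Z_\DR,W)\cong H^q(Z_\DR,W)$.
\end{thm}

\begin{proof}
Extend $W$ to the corresponding tensor bundle on $\overline Z$. By Theorem \eqref{t:metric}, we may replace $R$ by $\rho$, and Hitchin's metric by $h$, in the definition of tempered forms. So $\alpha$ is tempered if and only if, for some integer $k$, both $\alpha$ and $\dbar\alpha$ are $L^2$ forms on $\overline Z$ with values in $W(k\Delta)$.

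Here $\dbar\alpha$ is computed away from $\Delta$. But a $\dbar$-equation between $L^2$ forms which holds off a divisor also holds across it \cite[VIII, Lemma 7.3]{dem}. The tempered complex is therefore the increasing union of the $L^2$ Dolbeault complexes of the bundles $W(k\Delta)$ on the compact manifold $\overline Z$. By the Dolbeault theorem and GAGA its cohomology is
$$\varinjlim_k H^q(\overline Z,W(k\Delta))=H^q(Z_\DR,W).\qedhere$$
\end{proof}

\section{Weights of the \boldmath$\cx$-action}\label{s:wt}

We shall study the algebraic cohomology of $Z_\DR$ by degenerating it to $Z_\Dol$. A subscript $w$ denotes the part of weight $w$. The first lemma uses a familiar argument with local cohomology, as in Teleman \cite{tel}.

\begin{lem}\label{l:wt}
Let $Y$ be $Z_\Dol$ or $Z_\Hod$, and let $\cE$ be an equivariant vector bundle. Then the weights on $H^*(Y,\cE)$ are bounded below, and each has finite multiplicity. The weights on $H^q(Z_\Dol,\Om^p)$ are nonnegative, and
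$$\sum_{p+q=k}\dim H^q(Z_\Dol,\Om^p)_0\le b_k(Z).$$
\end{lem}

\begin{proof}
Filter $Y$ by open unions of Bia\l ynicki-Birula strata. Each stratum $S$ is an affine bundle over a projective fixed component $S_0$. We have $\Om_Y|_{S_0}=\Om_{S_0}\oplus U\oplus\mathcal N^*$, where $U$ and $\mathcal N$ have positive weights. Here $\mathcal N$ is the normal bundle of $S$, of rank $j$ say. Filter the local cohomology along $S$ by order of pole, and then by powers of the ideal of $S_0$ in $S$. This gives
$$\dim H^q(Y,\cE)_w\le\sum_S\sum_{a,b\ge0}\dim H^{q-j}\bigl(S_0,\cE\otimes\det\mathcal N\otimes\Sym^a\mathcal N\otimes\Sym^bU\bigr)_w ,$$
which proves the first assertion.

For $\cE=\Om^p$, note that $\det\mathcal N\otimes\Lambda^i\mathcal N^*=\Lambda^{j-i}\mathcal N$. So the weights on the right are nonnegative, and the part of weight zero is $H^{q-j}(S_0,\Om^{p-j})$. The stratification is perfect, that is, $b_k(Z)=\sum_Sb_{k-2j}(S_0)$, and the rest follows.
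\end{proof}

Let $\kappa\in H^1(Z_\Dol,T)$ be the Kodaira-Spencer class of $Z_\Hod$. It has weight $-1$. Put $\eta=\iota_\kappa\sigma\in H^1(Z_\Dol,\Om^1)_0$, where $\iota$ denotes contraction.

\begin{lem}\label{l:ks}
The class $\eta$ is a nonzero multiple of the Chern class of an ample line bundle, and $\iota_\kappa\eta=0$.
\end{lem}

\begin{proof}
The class $\eta$ for $Z$ is the restriction of the class for $M$, so for the first assertion we may take $Z=M$. Since $b_2(M)=1$, Lemma \eqref{l:wt} shows that $H^1(M_\Dol,\Om^1)_0$ is spanned by an ample class. In a twistor family, $\iota_\kappa\sigma$ is represented by a nonzero multiple of the K\"ahler form $\omega_I$. So $\eta$ is nonzero on a smooth Hitchin fiber.

The class $\iota_\kappa\eta\in H^2(Z_\Dol,\cO)$ has weight $-1$, so it vanishes by Lemma \eqref{l:wt}.
\end{proof}

\section{Finiteness for tensor bundles}\label{s:fin}

In this section $Z=M$. A tensor bundle $W$ is extended over $M_\Hod$ by using the relative tangent bundle. The argument is modeled on Bernstein's use of multiplicities for holonomic modules \cite{ber}. The part of holonomicity is played by the next proposition, which is a relative of Ng\^o's $\delta$-regularity \cite{ngo}.

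Let $X_j$ be the Hamiltonian vector field of $x_j$, and for $\xi\in\C^m=V^*$ put $X_\xi=\sum\xi_jX_j$. The first obstruction to extending $x_j$ over $M_\Hod$ is
$$o_j=\iota_\kappa dx_j=\pm\iota_{X_j}\eta\in H^1(M_\Dol,\cO).$$
Let $L$ be the analytic line bundle $\exp\sum\xi_jo_j$ on $M_\Dol\times V^*$. By Grauert's theorem, $\mathcal G=R(\mu\times1)_*(W\otimes L)$ is a perfect complex on $V\times V^*$. Its support is
$$\Sigma=\{(b,\xi):H^*(M_b,W\otimes L_\xi)\ne0\},$$
where $M_b$ is the scheme-theoretic fiber of $\mu$.

\begin{prop}\label{p:supp}
The analytic set $\Sigma$ has dimension at most $m$.
\end{prop}

\begin{proof}
By generic smoothness and noetherian induction, $V$ is a finite union of smooth locally closed strata $S$ with the following property. For $b\in S$, the image of $d\mu$ contains $T_bS$ at every point of $M_b$. Fix $b\in S$, and let $U\subset V^*$ be the annihilator of $T_bS$. Then $X_\xi$ has no zero on $M_b$ unless $\xi\in U$. Since $\dim S+\dim U=m$, it is enough to show that the fiber $\Sigma_b$ is {\em small}, meaning that it lies in countably many translates of $U$.

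The commuting fields $X_j$ act on the first infinitesimal neighborhood of $M_b$, which is a projective scheme. Let $G$ be the Zariski closure of their flows in its automorphism group. This is a connected commutative algebraic group acting on $M_b$, and $W|_{M_b}$ is $G$-equivariant. We prove that for every $G$-equivariant coherent sheaf $\cE$ on $M_b$, the set of $\xi$ with $H^*(\cE\otimes L_\xi)\neq0$ is small.

Argue by induction on the dimension of the support of $\cE$. After filtering $\cE$, we may assume it is a sheaf on an integral invariant subvariety. Let $\pi:Y\to M_b$ be an equivariant projective resolution of that subvariety. The cone of $\cE\to R\pi_*\pi^*\cE$ has equivariant cohomology sheaves with smaller support. So it is enough to treat an equivariant sheaf on $Y$.

The bundle $\pi^*L_\xi$ is pulled back from some $L'_\xi\in{\rm Pic}^0(\Alb Y)$. By the Leray spectral sequence we may therefore pass to an equivariant sheaf on $\Alb Y$. There $G$ acts by translations, through a surjection onto an abelian subvariety $A$, with kernel $G'$. The derived restriction of our sheaf to a coset of $A$ has cohomology sheaves induced from representations of the commutative group $G'$. These are successive extensions of the line bundles in ${\rm Pic}^0A$ induced from characters of $G'$. There are only countably many characters, and a nontrivial element of ${\rm Pic}^0A$ has no cohomology. So unless $L'_\xi|_A$ lies in a certain countable set, the twisted cohomology vanishes on every coset, and hence on $\Alb Y$.

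Now $L'_\xi|_A=\exp\ell(\xi)$ for a linear map $\ell:V^*\to H^1(A,\cO)$, and it remains to prove that $\ker\ell\subset U$. Let $\xi\notin U$. Then $X_\xi$ has no zero on $Y$, so by Matsushima's theorem \cite{mat} some holomorphic $1$-form $\beta$ on $Y$ has $\beta(X_\xi)\ne0$. Let $\theta$ be the pullback to $Y$ of a Fubini-Study form. Write the Dolbeault class of $\iota_{X_\xi}\theta$ as $\bar\alpha$, with $\alpha$ a holomorphic $1$-form. By Lemma \eqref{l:ks}, $\ell(\xi)$ is a nonzero multiple of $\bar\alpha|_A$. With $k=\dim Y$, every holomorphic $1$-form $\beta$ satisfies
$$k\int_Y\beta\wedge\bar\alpha\wedge\theta^{k-1}=\beta(X_\xi)\int_Y\theta^k .$$
Hence $\alpha\ne0$. Now take $\beta=\alpha$. The left side is nonzero, because $\theta$ is semipositive and generically positive. So $\alpha(X_\xi)\ne0$. The image of $X_\xi$ in $\Alb Y$ is tangent to $A$, and therefore $\ell(\xi)\ne0$.
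\end{proof}

We convert this into a bound on growth. Introduce variables $y_j$ of weight $d_j$. Let $\cA\subset\cO[\la^{-1},y]$ be the sheaf of algebras on $M_\Hod$ generated over $\cO$ by
$$u_j=(y_j-\tilde x_j)/\la,$$
where $\tilde x_j$ is any local extension of $x_j$. The sheaf $\cA$ does not depend on the extensions. It is equivariant, and locally it is the polynomial ring $\cO[u]$. For the filtration by degree in $u$, its associated graded is $\cO\otimes\C[u]$, with $u_j$ of weight $d_j-1\ge1$. Let $\cA_0$ be the restriction of $\cA$ to $M_\Dol$.

\begin{lem}\label{l:growth}
As $w\to\infty$, $\sum_{v\le w}\dim H^*(M_\Dol,W\otimes\cA_0)_v=O(w^m)$.
\end{lem}

\begin{proof}
Give $\xi_j$ weight $1-d_j$, and let $\cR\subset\C[[x,\xi]]$ be the span of the power series that are homogeneous for the weight. This is a noetherian graded ring. Its unique maximal homogeneous ideal is $(x,\xi)$, and its completion there is $\C[[x,\xi]]$. Moreover $\cR/(\xi)^k=\C[x,\xi]/(\xi)^k$.

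Modulo $(\xi)^k$ the bundle $L$ is algebraic and equivariant. So the cohomology of $W\otimes L$ modulo $(\xi)^k$ is computed by a minimal finite complex of graded free $\cR/(\xi)^k$-modules. Minimal complexes are unique up to isomorphism, so these are the reductions of a single finite complex $F^\bullet$ of graded free $\cR$-modules. Its completion is the completed stalk of $\mathcal G$ at the origin, by GAGA on the infinitesimal neighborhoods of the fiber. By Proposition \eqref{p:supp}, each module $H^i(F^\bullet)$ has dimension at most $m$ at the origin.

Let $Q=\C[x,u]$, made into an $\cR$-module by $\xi_j=\partial/\partial u_j$. The transition maps of $\cA_0$ translate $u_j$ by a cocycle representing $\pm o_j$. By Taylor's formula they are the transition functions of $L$ acting on $\C[u]$, up to the sign of $\xi$. The projection formula therefore gives
$$H^*(M_\Dol,W\otimes\cA_0)=H^*(F^\bullet\otimes_\cR Q).$$
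(In a given weight, both sides involve only a bounded degree in $u$.) Thus it is enough to prove the stated growth for $\Tor^\cR_*(E,Q)$, where $E$ is a finitely generated graded $\cR$-module of dimension at most $m$ at the origin.

Replace $E$ by its associated graded for the $(x,\xi)$-adic filtration, and then by a Gr\"obner degeneration of that. The result is a $\mathbb Z^{2m}$-graded $\C[x,\xi]$-module of the same dimension. At each step a free resolution of the new module lifts to a filtered free resolution of the old one. Since $Q$ is itself $\mathbb Z^{2m}$-graded, with finite-dimensional weight spaces, the dimensions of the weight spaces of $\Tor$ can only increase.

A finitely generated $\mathbb Z^{2m}$-graded module has a finite filtration by shifts of the coordinate rings of coordinate subspaces. In our case these are rings $\C[x_i,\xi_j:i\in I_1,\,j\in I_2]$ with $|I_1|+|I_2|\le m$. For such a ring, the Koszul complex shows that $\Tor$ is a shift of $\C[x_i,u_j:i\in I_1,\,j\in I_2]$. This is a polynomial ring in at most $m$ variables of positive weight, so it has the required growth.
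\end{proof}

\begin{thm}\label{t:fin}
For every tensor bundle $W$, $H^q(M_\DR,W)$ is finite-dimensional.
\end{thm}

\begin{proof}
Let $H=H^q(M_\Hod,W\otimes\cA)$. Its weights are bounded below by Lemma \eqref{l:wt}. The exact sequences
$$H_{w-1}\stackrel\la\longrightarrow H_w\longrightarrow H^q(M_\Dol,W\otimes\cA_0)_w$$
and Lemma \eqref{l:growth} then give $\dim H_w\le cw^m$ for large $w$.

On the other hand, the $\cx$-action trivializes the family where $\la\ne0$, so
$$H[\la^{-1}]=H^q(M_\DR,W)\otimes\C[\la^{\pm1},y].$$
Take $k$ independent classes in $H^q(M_\DR,W)$. After multiplication by a common power $\la^{w_0}$, they lift to $H_{w_0}$. The $y_j$ are global sections of $\cA$. Multiplying the lifts by all monomials in $\la$ and $y$ of weight $w-w_0$, we obtain independent elements of $H_w$. Their number is asymptotic to $kw^m/(m!\prod d_j)$. Hence $k\le c\,m!\prod d_j$.
\end{proof}

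\section{Calculation for differential forms}\label{s:forms}

We return to an arbitrary fixed locus $Z$, of dimension $2l$. Put $H^{p,q}=H^q(Z_\Dol,\Om^p)$ and $H=\bigoplus H^{p,q}$. Several operators act on $H$: the algebraic de Rham differential $\partial$, multiplication by $\sigma$ and by $\eta$, and contraction $\Lambda$ with the Poisson bivector. We normalize $\Lambda$ so that $[\sigma,\Lambda]=p-l$. Both $\sigma$ and $\eta$ commute with $\partial$. Since $[\iota_\kappa,\sigma]=\eta$ and $[\iota_\kappa,\Lambda]=0$, the Jacobi identity gives $[\eta,\Lambda]=\iota_\kappa$.

There is also the connecting map $\delta:H^{p,q}\to H^{p,q+1}$ of the first-order deformation of $\Om^p$ along $Z_\Hod$. It is the Lie derivative along a \v Cech cocycle for $\kappa$. So Cartan's formula and Lemma \eqref{l:ks} give
\begin{equation}\label{e:delta}
\pm\delta=[\iota_\kappa,\partial]=[\eta,[\Lambda,\partial]],\qquad[\eta,\delta]=0 .
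\end{equation}

\noindent{\bf The perverse filtration on \boldmath$H$.}
Saito's decomposition theorem \cite{saito} holds for filtered de Rham complexes. It gives a finite increasing $\Ga$-invariant filtration $P$ on $H$. Write $G^{p,q}_i=\gr^P_iH^{p,q}$ and $G=\bigoplus G_i^{p,q}$. We need three facts, all stated in the introduction of \cite{sch} with indices shifted by $l$.

\begin{itemize}
\item[(a)] The operator $\partial$ preserves $P$, and so induces $\partial_0$ on $G$. The Hodge-de Rham spectral sequence of $Z_\Dol$ is the direct sum over $i$ of spectral sequences which begin with $(G_i,\partial_0)$ and converge to $\gr^P_iH^*(Z,\C)$.

\item[(b)] The ample class $\eta$ maps $P_i$ to $P_{i+2}$. The induced operator $\eta_2$ gives isomorphisms $\eta_2^j:G^{p,q}_{l-j}\to G^{p+j,q+j}_{l+j}$. This is the relative hard Lefschetz theorem.

\item[(c)] The form $\sigma$ maps $P_i$ to $P_{i+1}$. The induced operator $\sigma_1$ gives isomorphisms $\sigma_1^j:G_i^{l-j,q}\to G_{i+j}^{l+j,q}$. This is Schnell's theorem, valid for any proper Lagrangian fibration of a K\"ahler holomorphic symplectic manifold over a smooth base.
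\end{itemize}

Schnell works with complexes of analytic sheaves on the base. In our case the complexes and morphisms are algebraic, and the assertions can be checked after analytification. The statements above follow by taking algebraic hypercohomology.

The next lemma uses the Weyl reflections introduced in \cite{sch}.

\begin{lem}\label{l:weyl}
The operator $\delta$ maps $P_i$ to $P_{i+1}$. The induced operator $\delta_1$ is conjugate to $\pm\partial_0$ by a $\Ga$-equivariant automorphism of $G$ that takes $G_i^{p,q}$ into bidegree $(2l-i,\,p+q-i)$.
\end{lem}

\begin{proof}
Filter $H$ by the value of $2i-p$. By (c), $\sigma$ preserves this filtration and satisfies hard Lefschetz on each graded piece, and hence on each step. So each step is a submodule for the ${\mathfrak{sl}}_2$ generated by $\sigma$ and $\Lambda$. Thus $\Lambda$ maps $P_i$ to $P_{i-1}$, and induces an operator $\Lambda_{-1}$ on $G$. The first assertion now follows from \eqref{e:delta}.

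There are two actions of ${\mathfrak{sl}}_2$ on $G$. The first has raising operator $\sigma_1$ and weight $p-l$. The second, given by (b), has raising operator $\eta_2$ and weight $i-l$. Their weights are bounded, so both integrate to $\SL_2$, on $G$ and on $\End G$. Let $w_1$ and $w_2$ be the Weyl elements.

For the first action, $\partial_0\in\End G$ has weight $1$ and is killed by the raising operator. So it generates a two-dimensional representation, and $w_1$ conjugates it to $\pm[\Lambda_{-1},\partial_0]$. For the second action, $[\Lambda_{-1},\partial_0]$ has weight $-1$, and by \eqref{e:delta} it is killed by the square of the raising operator. So it too lies in a two-dimensional representation, and $w_2$ conjugates it to $\pm[\eta_2,[\Lambda_{-1},\partial_0]]=\pm\delta_1$.

Finally, the two elements act on the indices by
$$w_1:(i,p,q)\mapsto(i+l-p,\,2l-p,\,q),\qquad w_2:(i,p,q)\mapsto(2l-i,\,p+l-i,\,q+l-i).$$
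So $w_2w_1$ has the stated effect on bidegrees.
\end{proof}

\begin{prop}\label{p:perv}
As representations of $\Ga$, $H^q(Z_\DR,\Om^p)\cong\gr^P_pH^{p+q}(Z,\C)$.
\end{prop}

\begin{proof}
By Cartan's formula for the Euler vector field, $(H,\partial)$ is exact in every nonzero weight. By Lemma \eqref{l:wt}, its cohomology in total degree $k$ therefore has dimension at most $b_k(Z)$. So the Hodge-de Rham spectral sequence of $Z_\Dol$ degenerates at $E_2$. By (a), the cohomology of $(G_i,\partial_0)$ in total degree $k$ is $\gr^P_iH^k(Z,\C)$. Lemma \eqref{l:weyl} and relative hard Lefschetz now show that the cohomology of $(G,\delta_1)$ in bidegree $(p,q)$ is
$$\gr^P_{2l-p}H^{2l-p+q}(Z,\C)\cong\gr^P_pH^{p+q}(Z,\C).$$
The spectral sequence of a finitely filtered complex shows that the cohomology of $(H,\delta)$ in the same bidegree is isomorphic to a subquotient of this representation.

Next consider the graded $\C[\la]$-module $E=H^q(Z_\Hod,\Om^p_{Z_\Hod/\C})$, and let $E'$ be its quotient by torsion. By Lemma \eqref{l:wt} the weights are bounded below, so $E'$ is free. Hence
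$$H^q(Z_\DR,\Om^p)=E'/(\la-1)E'\cong E'/\la E'.$$
Now $E/\la E$ embeds in $\ker\delta\subset H^{p,q}$, and every element of the image of $\delta$ is the reduction of a torsion element of $E$. So $E'/\la E'$ is a subquotient of the cohomology of $\delta$.

We conclude that $H^q(Z_\DR,\Om^p)$ is isomorphic to a subquotient of $\gr^P_pH^{p+q}(Z,\C)$. But the Hodge-de Rham spectral sequence of $Z_\DR$ gives
$$\sum_{p+q=k}\dim H^q(Z_\DR,\Om^p)\ge b_k(Z).$$
So none of these subquotients is proper.
\end{proof}

\section{The mirror identity}\label{s:mirror}

Let $\chi_\ga=\langle\ga,\cdot\,\rangle$ be the character of $\Ga$ given by the Weil pairing, and denote isotypic parts by subscripts. Let $a$ be an integer with $ae\equiv d$ modulo $r$. We use two known results.

First, by \cite[Proposition A.1]{lw}, the flat line bundle $L_{\hat B^d,\ga}$ on $(M^e)^\ga$ is trivial, and $\Ga$ acts on it by $\chi_\ga^{-a}$. For prime $r$ this is already in \cite{ht}. Second, by \cite[Theorem 0.5]{ms},
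\begin{equation}\label{e:ms}
\dim\gr^P_iH^k(M^d,\C)_{\chi_\ga}=\dim\gr^P_{i-F(\ga)}H^{k-2F(\ga)}\bigl((M^e)^\ga,\C\bigr)_{\chi_\ga^a} .
\end{equation}

\begin{proof}[Proof of Theorem \eqref{t:main}]
Part (i) follows from Theorems \eqref{t:gaga} and \eqref{t:fin}. Part (ii) follows from Theorem \eqref{t:gaga} and Proposition \eqref{p:perv} with $Z=M^d$.

For (iii), apply the last two results to $Z=(M^e)^\ga$. They show that the term of \eqref{e:st} indexed by $\ga$ is the right side of \eqref{e:ms}, with $i=p$ and $k=p+q$. As $\ga$ runs through $\Ga$, $\chi_\ga$ runs through all its characters. Therefore
$$h^{p,q}_\tp(\hat M^e_\DR;\hat B^d)=\dim\gr^P_pH^{p+q}(M^d,\C)=h^{p,q}_\tp(M^d_\DR)=h^{n-p,q}_\tp(M^d_\DR),$$
where the last step is \eqref{e:sym}.
\end{proof}

\noindent{\bf An example.}
Take $r=g=2$, so that $n=6$. The perverse filtration is known from \cite{dchm}, and the nonzero numbers $h^{p,q}_\tp(M_\DR)$ are
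$$\begin{array}{c|ccccccc}
 & p=0&1&2&3&4&5&6\\ \hline
q=0&1&&1&&1&&1\\
q=1&&&4&&4&&\\
q=2&&&1&30&1&&
\end{array}$$
On the mirror, the entry $30$ comes from the fifteen twisted sectors. The table shows that one feature of the compact case is lost, namely the symmetry between $p$ and $q$.

\medskip\noindent{\bf The character variety.}
The theorem also reconciles the two algebraic structures. By part (i), the tempered Hodge numbers are the dimensions of the groups $H^q(\Om^p)$ of the de Rham space. By part (ii), wherever the $P=W$ identity holds, $h^{p,q}_\tp$ is also the dimension of the graded piece of weight $2p$ in $H^{p+q}$ of the character variety. For prime $r$ that identity follows from \cite{pw,hmms} and \cite{dcms}; for general groups see the recent preprint of Su \cite{su}. It would be interesting to describe the tempered cohomology of the other tensor bundles in terms of the character variety as well.

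\end{document}
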